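# POSITIVE PROPORTION OF NON-ZERO SYMMETRIC CUBE CENTRAL VALUES

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For Hecke eigenforms of level one, ordered by weight, the central value is non-zero a positive proportion of the time for the standard L-function [15] and for the symmetric square [16]. Much less is known for the symmetric cube. Building on the period criterion of Ginzburg, Jiang and Rallis [7], Hoffstein, Jung and Lee [11] found infinitely many non-zero central values for Maass forms over $\mathbf{Q}(\sqrt{-3})$; see also [3]. Huang and Södergren [13] recently evaluated the first moment for Maass forms over $\mathbf{Q}$ and deduced a quantitative non-vanishing result. To reach a positive proportion by the usual method, one would also need a sharp second moment. To our knowledge, a positive proportion has not been obtained for the cusp forms of any fixed level. In this paper we obtain it, by a $p$-adic argument which uses no moments. All L-functions are normalized to have center $1/2$.

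**Theorem 1.1.** *Let $q$ be a prime, let $p\neq q$ be an odd prime and let $m\geq 2$. Order the holomorphic newforms $f$ on $\Gamma_0(qp^{2m})$ by weight. Then those satisfying*

$$(1.1)\qquad L(\tfrac12,\mathrm{Sym}^3f)\neq0,\qquad L(\tfrac12,f)\neq0$$

*have positive lower density.*

The smallest level covered is $162$. None of these forms has complex multiplication, since $q$ divides the level exactly once. Let $\nu(k)$ be the number of newforms of weight $k$ on $\Gamma_0(qp^{2m})$ which satisfy (1.1). There are $O(k)$ newforms of weight $k$. Thus, Theorem 1.1 follows from the next result, which concerns individual weights.

**Theorem 1.2.** *For every $\varepsilon>0$ there is a constant $c>0$ such that $\nu(k)\geq ck$ for a set of weights $k$ of lower density at least $1-\varepsilon$ in the positive even integers.*

A single $p$-adic family supplies only a bounded number of forms in each weight. To prove Theorem 1.2, we construct infinitely many families over one disc of weights, and we bound the number of exceptional weights in each of them.

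**Theorem 1.3.** *Every $r_0\in\mathbf{Z}_p$ outside a countable set lies in a residue class $\Omega$ modulo a power of $p$ with the following property. There is a constant $B$ such that, for every sufficiently large integer $n\in\Omega$ divisible by $p-1$, and for all but at most $Bn$ positive integers $r\in\Omega$, there is a newform $f_{n,r}$ of weight $2r+2$ on $\Gamma_0(qp^{2m})$ which satisfies (1.1). For fixed $r$, the forms $f_{n,r}$ are distinct.*

*Remark 1.4.* Some ramification is necessary in Theorem 1.1, because the symmetric cube of a holomorphic form of level one has root number $-1$. The prime $q$ corrects this sign. The factor $p^{2m}$ is required only by our method. We do not treat squarefree level, and we do not compute the proportion.

The paper is arranged as follows. Section 2 sets up overconvergent forms on the definite quaternion algebra of discriminant $q$. Section 3 introduces a cubic form $Q$ on these spaces, whose non-vanishing at a classical eigenform implies (1.1). It is the restriction to the diagonal of the trilinear form behind the balanced triple product $p$-adic L-functions of Greenberg and Seveso [8] and of Hsieh [12].

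Section 4 contains the main estimate. The Atkin–Lehner involution takes a form of weight $2n+2$ and bounded slope to a form of slope about $2n$. We show that the new form deforms over a disc whose radius is independent of $n$, and we bound the norm of the deformation. Liu, Wan and Xiao [18] used this symmetry of slopes to describe the boundary of the eigencurve. Newton and Thorne [20] used it to pass between families in their proof of symmetric power functoriality. Here it carries a lower bound for $|Q|$ from one family to another.

Section 5 produces a first family on which $Q$ is non-zero, by deforming the constant function. In section 6, we find that $Q$ is bounded by $p^{O(n)}$ on the $n$-th family and is at least $p^{-O(n)}$ at one point of it. It therefore has $O(n)$ zeros in a smaller disc. This linear bound is what gives a positive proportion.

2020 *Mathematics Subject Classification.* Primary 11F67; Secondary 11F33, 11F85.
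*Key words and phrases.* Symmetric cube L-functions, central values, triple products, overconvergent forms, Fredholm determinants.

## 2. Overconvergent forms and classical forms

We work over $\mathbf{C}_p$, with $|p|=1/p$, and we fix an isomorphism $\mathbf{C}_p\cong\mathbf{C}$. Let $D$ be the quaternion algebra over $\mathbf{Q}$ ramified at $q$ and $\infty$. Let $O_D$ be a maximal order, and identify $D_p^\times$ with $G=\mathrm{GL}_2(\mathbf{Q}_p)$. Put

$$X=D^\times\backslash(D\otimes\mathbf{A}_f)^\times\Big/\mathbf{A}_f^\times D_q^\times\prod_{\ell\neq p,q}O_{D,\ell}^\times .$$

This is a compact space. The group $G$ acts on it on the right, with the center acting trivially, and preserves a probability measure $dg$. Let $H$ be the group of matrices in $\mathrm{GL}_2(\mathbf{Z}_p)$ whose lower left entry is divisible by $p^m$. Put

$$\gamma_b=\begin{pmatrix}1&b\\0&p\end{pmatrix}\quad(0\le b<p),\qquad w=\begin{pmatrix}0&1\\p^m&0\end{pmatrix}.$$

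Then $H\gamma_0H$ is the disjoint union of the cosets $H\gamma_b$.

Fix a character $\psi$ of $\mathbf{Z}_p^\times$ of order $p^{m-1}$. Its conductor is $p^m$. Let $\mathcal{W}$ be the closed disc of continuous characters $\tau$ of $\mathbf{Z}_p^\times$ which are trivial on the roots of unity and satisfy

$$|\tau(1+p)-1|\leq|\psi(1+p)-1|.$$

We set $\tau(p)=1$. Write $x=\omega(x)\langle x\rangle$, where $\omega$ is the Teichmüller character. The disc $\mathcal{W}$ contains the trivial character and the characters

$$\tau_r^{\pm}(x)=\psi(x)^{\pm1}\langle x\rangle^r,\qquad |r|\le1.$$

**Lemma 2.1.** *(i) The function $\tau(1+y)$, $y\in p^m\mathbf{Z}_p$, extends to an analytic function of $\tau\in\mathcal{W}$ and $|y|\le p^{1/2-m}$. It differs from $1$ by a function of norm less than $1$.*

*(ii) Let $r_0\in\mathbf{Z}_p$ and $e\geq1$. The function $(1+y)^r$ is analytic and has absolute value $1$ for $|r-r_0|\le p^{-e}$ and $|y|\le p^{-1/2}$. It differs from $(1+y)^{r_0}$ by at most $p^{-e}$.*

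*Proof.* On $\mathcal{W}$ we have $\mathrm{ord}_p(\tau(1+p)^{p^{m-1}}-1)\geq p/(p-1)$. Hence $\tau(1+y)=\exp(s\log(1+y))$, where $s$ is analytic on $\mathcal{W}$ and $\mathrm{ord}_p s\geq 1+\frac1{p-1}-m$. This gives (i). For (ii), the binomial series $(1+y)^{r_0}$ has integral coefficients. Multiply it by $\exp((r-r_0)\log(1+y))$, noting that $|\log(1+y)|\le p^{-1/2}$ since $p$ is odd. $\square$

Let $A_\theta$ be the space of power series converging on $|z|\le p^\theta$, with the Gauss norm. A matrix $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ in the monoid generated by $H$ and $\gamma_0$ acts in weight $\tau$ by

$$(2.1)\qquad(\gamma f)(z)=\frac{\tau(a+cz)^2}{\tau(\det\gamma)}\,f\Big(\frac{b+dz}{a+cz}\Big).$$

By Lemma 2.1, this defines an action by operators of norm at most $1$ in two cases:

- $\tau\in\mathcal{W}$ and $0\le\theta\le 1/2$;
- $\tau=\tau_r^\pm$, with $r$ within $1/p$ of $\mathbf{Z}_p$, and $0\le\theta\le m-1/2$.

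We always assume that we are in one of these cases. Formula (2.1) realizes all the symmetric powers inside one module of infinite rank, on which the action is uniformly continuous in the weight. This device is used in [2] for quaternionic forms and in [24, section 7] for $\sigma$-modules.

For $\theta\in\{1/2,3/2,\dots,m-1/2\}$, let $\mathcal{D}_\theta$ be the space of continuous linear forms $\mu$ on $A_\theta$ with $|\mu(z^j)|p^{-j\theta}\to0$. Its norm is

$$\|\mu\|_\theta=\max_j|\mu(z^j)|p^{-j\theta}.$$

We call the numbers $\mu(z^j)$ the moments of $\mu$. Put $(\mu|\gamma)(f)=\mu(\gamma f)$. The forms with bounded moments are dense in $\mathcal{D}_\theta$, and they are stable under this action because they make up the dual of $A_0$. Thus, $\mathcal{D}_\theta$ is stable too.

**Definition 2.2.** The space $S_\theta$ of **overconvergent forms** of weight $\tau$ consists of the functions $\Phi:X\to\mathcal{D}_\theta$ with $\Phi(gh)=\Phi(g)|h$ for all $h\in H$. Its norm is $\|\Phi\|_\theta=\max_g\|\Phi(g)\|_\theta$.

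We have $S_\theta\subset S_{\theta+1}$ and $\|\Phi\|_{\theta+1}\le\|\Phi\|_\theta$. The next lemma shows that these Banach spaces do not depend on $\tau$. Only the operators on them do.

**Lemma 2.3.** *There are representatives $g_1,\dots,g_d$ of $X/H$ such that $\Phi\mapsto(\Phi(g_i))_i$ identifies $S_\theta$ isometrically with the subspace of $\mathcal{D}_\theta^d$ on which a certain set of moments vanishes. This set depends only on the restriction of $\tau$ to the roots of unity.*

*Proof.* The set $X/H$ is finite, and the stabilizer in $H/\mathbf{Z}_p^\times$ of a point of $X$ is finite. It has no element of order $p$. Indeed, such an element has $\mathrm{tr}^2/\det=2+\zeta_p+\zeta_p^{-1}$, which forces $p=3$ and $\mathrm{tr}^2/\det=1$. The ratio $x$ of its diagonal entries would then satisfy $x^2+x+1\equiv0\pmod 9$, which is impossible.

The stabilizer therefore embeds in $\mathbf{F}_p^\times$ by the ratio of the diagonal entries, and it is cyclic. By Hensel's lemma, a generator is conjugate in $H$ to a diagonal matrix. Choose the $g_i$ with diagonal stabilizers. For a root of unity $\zeta$, the matrix $\mathrm{diag}(1,\zeta)$ multiplies $z^j$ by $\zeta^j\tau(\zeta)^{-1}$. The lemma follows. $\square$

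For $\ell\nmid pq$, let $T_\ell$ be the usual sum of $\ell+1$ right translations at $\ell$. Define

$$(U\Phi)(g)=\sum_{b=0}^{p-1}\Phi(g\gamma_b^{-1})|\gamma_b .$$

These operators commute and have norm at most $1$. Let $T$ be a finite $\mathbf{Z}$-linear combination of the $T_\ell$, to be chosen in section 5. Then $t=1+pT$ is an invertible isometry. We write

$$V_r^{+}=tU\ \text{ in weight }\tau_r^+,\qquad V_r^{-}=t^{-1}U\ \text{ in weight }\tau_r^- .$$

The factor $t$ serves only to make a certain eigenvalue simple.

**Lemma 2.4.** *(i) The operator $U$ on $S_{1/2}$ is completely continuous over the ring of analytic functions on $\mathcal{W}$.*

*(ii) Let $r_0\in\mathbf{Z}_p$, $e\ge1$ and $\theta\le m-3/2$. For $|r-r_0|\le p^{-e}$, the operator $V_r^\pm$ maps $S_{\theta+1}$ to $S_\theta$, is analytic in $r$, and satisfies*

$$\|V_r^\pm\Phi\|_\theta\le\|\Phi\|_{\theta+1},\qquad\|(V_r^\pm-V_{r_0}^\pm)\Phi\|_\theta\le p^{-e}\|\Phi\|_{\theta+1}.$$

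*Proof.* The map $f(z)\mapsto f(b+pz)$ sends $A_\theta$ to $A_{\theta+1}$ with norm at most $1$, for every $\theta\ge0$. Taking $\theta=0$, we see that all moments of $U\Phi$ are bounded by $\|\Phi\|_{1/2}$. This gives (i). In the coordinates of Lemma 2.3, the weight enters $U$ and $T_\ell$ only through the action of finitely many elements of $H$. Thus, (ii) follows from Lemma 2.1(ii). $\square$

In particular, $V_r^\pm$ is completely continuous on each $S_\theta$. Its generalized eigenvectors with non-zero eigenvalue all lie in $S_{1/2}$.

Next, let $r\geq0$ be an integer. Let $P_r$ be the space of polynomials of degree at most $2r$, on which $G$ acts by

$$(\rho(\gamma)f)(z)=\frac{(a+cz)^{2r}}{(\det\gamma)^r}\,f\Big(\frac{b+dz}{a+cz}\Big).$$

Let $G$ act on functions $\phi:X\to P_r^\vee$ by $(\gamma\phi)(g)=\phi(g\gamma)\circ\rho(\gamma)^{-1}$. Let $\Pi_r$ be the space of functions fixed by some open subgroup. By the Jacquet–Langlands correspondence, $\Pi_r$ is the direct sum of the local components $\pi_p$ of the newforms of weight $2r+2$ and trivial character which are Steinberg at $q$ and unramified outside $pq$. When $r=0$, there are also some one-dimensional summands. On the summand attached to $f$, the operator $T_\ell$ acts by $\ell^{-r}a_\ell(f)$.

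For a character $\chi$ of $(\mathbf{Z}/p^m)^\times$, let $M(r,\chi)$ be the finite-dimensional subspace of $\Pi_r$ on which $H$ acts by $\chi(a/d)$. Suppose that $\tau(x)=\chi(x)x^r$ on $\mathbf{Z}_p^\times$. For $\tau=\tau_r^\pm$, this holds with $\chi=\psi^{\pm1}\omega^{-r}$, which has conductor $p^m$. Restricting $\Phi(g)$ to $P_r$ gives an exact sequence

$$(2.2)\qquad0\to S_\theta^0\to S_\theta\to M(r,\chi)\to0.$$

We call the image of $\Phi$ its **classical part**. The sequence is compatible with $T_\ell$ and $U$, where on $M(r,\chi)$ we have

$$U=p^ru,\qquad u=\sum_{b=0}^{p-1}\gamma_b^{-1}.$$

Give $M(r,\chi)$ the norms $\|\phi\|_\theta=\max_{g}\max_{j\le2r}|\phi(g)(z^j)|p^{-j\theta}$. Setting the higher moments at the points $g_i$ equal to zero defines a section of (2.2). This section is an isometry for every $\theta$.

**Lemma 2.5.** *The involution $w$ maps $M(r,\chi)$ onto $M(r,\chi^{-1})$, and*

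$$(2.3)\qquad\|w\phi\|_\theta=p^{(m-2\theta)r}\|\phi\|_{m-\theta}.$$

*If $\chi$ has conductor $p^m$, then $wUwU=p^{2r+1}$ on $M(r,\chi)$.*

*Proof.* Conjugation by $w$ preserves $H$ and exchanges the diagonal entries. Formula (2.3) follows from $\rho(w)z^j=\pm p^{m(r-j)}z^{2r-j}$. Modulo the center, we have

$$w\gamma_c^{-1}w\gamma_b^{-1}=\begin{pmatrix}1&-b/p\\0&1\end{pmatrix}\begin{pmatrix}1-p^{m-1}bc&p^{m-2}b^2c\\-p^mc&1+p^{m-1}bc\end{pmatrix}.$$

Since $m\geq2$, the last matrix lies in $H$ and acts by $\chi(1-2p^{m-1}bc)$. The sum of these numbers over $c$ is $p$ if $b=0$ and is zero otherwise. Hence $wuwu=p$. $\square$

## 3. The cubic form and L-functions

In this section, $\chi$ has conductor $p^m$. An **eigenform** is a non-zero element of $M(r,\chi)$ which is an eigenvector of $U$ and of all the $T_\ell$. Its $U$-eigenvalue is non-zero by Lemma 2.5. By strong multiplicity one, it lies in a single summand $\pi_p$ of $\Pi_r$.

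For $y\neq0$, let $\mu_y$ be the character of $\mathbf{Q}_p^\times$ which extends $\chi$ and takes $p$ to $y/p$. Let $I(y)$ be the representation of $G$ on the locally constant functions $F$ satisfying

$$F\Big(\begin{pmatrix}a&*\\0&d\end{pmatrix}g\Big)=\mu_y(a/d)F(g).$$

It is an irreducible principal series of conductor $p^{2m}$. Its twist by $\mu_y^{-1}\circ\det$ has conductor $p^m$. By the theory of newvectors [4] for this twist, the vectors in $I(y)$ on which $H$ acts by $\chi(a/d)$ form a line. This line is spanned by the function $v_y$ which has $v_y(1)=1$ and is supported on the product of the upper triangular group with $H$.

**Lemma 3.1.** *Let $\phi\in\pi_p$ be an eigenform with $u\phi=y\phi$. Then there is an isomorphism $\pi_p\cong I(y)$ taking $\phi$ to $v_y$. In particular, $\phi$ corresponds to a newform of weight $2r+2$ on $\Gamma_0(qp^{2m})$, and this newform determines the line spanned by $\phi$ in $M(r,\chi)$.*

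*Proof.* The vector $u^j\phi=y^j\phi$ is a translate of the sum of the vectors $\begin{pmatrix}1&x\\0&1\end{pmatrix}\phi$ over $x\in p^{-j}\mathbf{Z}_p/\mathbf{Z}_p$. These sums are therefore non-zero, so $\phi$ has non-zero image in the Jacquet module. On that module, $u$ acts as $p$ times the operator $\mathrm{diag}(p,1)$. Thus, the character $\mu_y(a/d)$ of the diagonal torus occurs in it. Frobenius reciprocity gives the isomorphism. $\square$

Let $\Delta=(z_1-z_2)(z_2-z_3)(z_3-z_1)$. The polynomial $\Delta^r$ is a $G$-invariant element of $P_r^{\otimes3}$. Hence

$$J(\phi_1\otimes\phi_2\otimes\phi_3)=\int_X\big(\phi_1(g)\otimes\phi_2(g)\otimes\phi_3(g)\big)(\Delta^r)\,dg$$

is a $G$-invariant trilinear form on $\Pi_r$. For a vector $\phi$ in any representation of $G$, put

$$\delta(\phi)=\delta_1^{-1}\phi\otimes\delta_2^{-1}\phi\otimes\delta_3^{-1}\phi,\qquad\delta_a=\begin{pmatrix}1&a\\0&p^m\end{pmatrix}.$$

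We now interpolate $J(\delta(\phi))$ in the weight. Since $\Delta(1,2,3)=2$ is a unit, Lemma 2.1(i) shows that

$$\kappa_\tau=\tau\big(\Delta(1+p^mz_1,\,2+p^mz_2,\,3+p^mz_3)\big)$$

is analytic of norm $1$ for $\tau\in\mathcal{W}$ and $|z_i|\le p^{1/2}$. Let $H'$ be the principal congruence subgroup of level $p^{2m}$. Fix a set of representatives of the finite set $X/H'$.

**Definition 3.2.** For $\Phi\in S_{1/2}$ of weight $\tau\in\mathcal{W}$, define the **cubic form**

$$Q(\Phi)=\sum_{g\in X/H'}\mathrm{vol}(gH')\,\big(\Phi(g\delta_1^{-1})\otimes\Phi(g\delta_2^{-1})\otimes\Phi(g\delta_3^{-1})\big)(\kappa_\tau).$$

This is analytic in $\tau$ and $\Phi$. There is a constant $c_0$, independent of $\tau$, such that

$$(3.1)\qquad|Q(\Phi)|\le c_0\|\Phi\|_{1/2}^3 .$$

If $\tau(x)=\chi(x)x^r$, then $\kappa_\tau=\chi(2)p^{3mr}(\rho(\delta_1)\otimes\rho(\delta_2)\otimes\rho(\delta_3))\Delta^r$. Let $\phi$ be the classical part of $\Phi$. The vectors $\delta_a^{-1}\phi$ are fixed by $H'$, so

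$$(3.2)\qquad Q(\Phi)=\chi(2)p^{3mr}J(\delta(\phi)).$$

**Proposition 3.3.** *Assume that the classical part of $\Phi$ is an eigenform and that $Q(\Phi)\neq0$. Then the corresponding newform $f$ satisfies (1.1).*

*Proof.* Let $\pi^D$ be the automorphic representation of $D^\times$ attached to $f$. Each $\phi\in\pi_p$ and $v\in P_r$ give an automorphic form $g\mapsto\phi(g_{\mathrm{fin}})(\rho(g_p^{-1}g_\infty)v)$ in $\pi^D$. By (3.2), the integral of the product of some three of these forms is non-zero. The theorem of Harris and Kudla [9] (see also Ichino [14]) says that such an integral can be non-zero only if $L(1/2,f\times f\times f)\neq0$. We have

$$L(s,f\times f\times f)=L(s,\mathrm{Sym}^3f)\,L(s,f)^2 .$$

Both factors are entire, the first by Kim and Shahidi [17]. Hence neither vanishes at $1/2$. $\square$

We also need to know how $Q$ changes under the Atkin–Lehner involution. A rough bound is enough.

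**Lemma 3.4.** *There is a constant $A>0$, depending on $\chi$ but not on $r$, with the following property. If $\phi\in M(r,\chi)$ is an eigenform with $u\phi=y\phi$ and $|y|\geq A$, then*

$$|J(\delta(\phi))|\le|y|^A\,|J(\delta(w\phi))|.$$

*Proof.* Let $K$ be the field generated by the values of $\chi$, and let $Y$ be an indeterminate. We claim that $\delta(wv_Y)$ spans the $G$-coinvariants of $I(Y)^{\otimes3}$ over $K(Y)$.

Coinvariants commute with extension of scalars. We may thus replace $Y$ by a transcendental complex number $y_0$ of modulus $\sqrt p$. By Prasad [21], the space of invariant trilinear forms on $I(y_0)$ has dimension at most one. So it suffices to find an invariant form which is non-zero on $\delta(wv_{y_0})$.

Write $\mu=\mu_{y_0}$, and represent $F\in I(y_0)$ by the function $f(z)=F\big(w\begin{pmatrix}1&z\\0&1\end{pmatrix}\big)$ on $\mathbf{Q}_p$. The action of $G$ becomes

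$$(\gamma f)(z)=\mu(\det\gamma)\,\mu(a+cz)^{-2}f\Big(\frac{b+dz}{a+cz}\Big).$$

Consider the standard integral

$$\int_{\mathbf{Q}_p^3}f_1(z_1)f_2(z_2)f_3(z_3)\,\mu(\Delta)\,|\Delta|^{-1}\,dz_1dz_2dz_3 .$$

A change of variables shows that the integrand is a $G$-equivariant density on the compact space $\mathbf{P}^1(\mathbf{Q}_p)^3$. Its kernel has modulus $|\Delta|^{-1/2}$, which is locally integrable. Thus, the integral converges and is invariant.

The vector $wv_{y_0}$ is the characteristic function of $\mathbf{Z}_p$. Hence $\delta(wv_{y_0})$ is a non-zero multiple of the characteristic function of $\prod_{a=1}^3(a+p^m\mathbf{Z}_p)$. The kernel is constant on this set. The claim follows.

We obtain a finite identity

$$\delta(v_Y)=R(Y)\,\delta(wv_Y)+\sum_i(h_i-1)x_i,$$

with $R\in K(Y)$, $h_i\in G$ and $x_i\in I(Y)^{\otimes3}$. Each $x_i$ takes finitely many values on $\mathrm{GL}_2(\mathbf{Z}_p)^3$. So the identity can be specialized at all but finitely many $y\in\mathbf{C}_p^\times$. By Lemma 3.1, it then gives $J(\delta(\phi))=R(y)J(\delta(w\phi))$. For $A$ large enough, $|y|\geq A$ excludes the exceptional values and implies $|R(y)|\le|y|^A$. $\square$

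## 4. Uniform families of eigenforms

We shall deform eigenvectors whose eigenvalues tend to zero. To do so uniformly, we measure the resolvent with two different norms. Let $V$ be one of the operators $V_r^\pm$, and let $\theta\le m-3/2$.

**Definition 4.2.**¹ Let $\Psi\in S_\theta$ be an eigenvector of $V$ with eigenvalue $\beta\neq0$, and let $C\geq1$. We say that $\Psi$ is **$C$-isolated at $\theta$** if every $x\in S_\theta$ can be written as

$$(4.1)\qquad x=(\beta-V)\xi+\beta\zeta,\qquad\xi\in S_\theta,\quad\zeta\in\mathbf{C}_p\Psi,$$

with $\|\xi\|_{\theta+1}\le C\|x\|_\theta$ and $\|\zeta\|_{\theta+1}\le C\|x\|_\theta$.

¹ Statements in this section are numbered from 4.2, so that "4.1" always refers to the decomposition (4.1).

Since $\beta\zeta=V\zeta$ and $\beta\xi=x+V\xi-V\zeta$, Lemma 2.4 then gives the further bounds

$$(4.2)\qquad\|\beta\xi\|_\theta\le C\|x\|_\theta,\qquad\|\beta\zeta\|_\theta\le C\|x\|_\theta .$$

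If the generalized eigenspace of $\beta$ is a line, the Riesz decomposition [23] shows that $\Psi$ is $C$-isolated for some $C$.

**Lemma 4.3.** *Let $r\geq0$ be an integer. If $\Psi$ is $C$-isolated and its classical part $\phi$ is non-zero, then $\phi$ is an eigenform.*

*Proof.* Let $E$ be the generalized $\beta$-eigenspace of $V$ in the classical space. By (4.1), we have $E=(\beta-V)E+\mathbf{C}_p\phi$. The operator $\beta-V$ is nilpotent on $E$ and kills $\phi$, so $E=\mathbf{C}_p\phi$. The operators $U$ and $T_\ell$ preserve $E$. $\square$

**Lemma 4.4.** *Let $r_0\in\mathbf{Z}_p$, and let $V_r$ denote one of the two families $V_r^\pm$. Let $\Psi$ be an eigenvector of $V_{r_0}$, with eigenvalue $\beta$, which is $C$-isolated at $\theta$. Let $p^{-e}<C^{-2}$. Then on the disc $|r-r_0|\le p^{-e}$ there are analytic functions $\Psi(r)\in S_\theta$ and $\beta(r)$ such that*

$$V_r\Psi(r)=\beta(r)\Psi(r),\quad\Psi(r_0)=\Psi,\quad\|\Psi(r)\|_{\theta+1}=\|\Psi\|_{\theta+1},\quad|\beta(r)|=|\beta|.$$

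*Each $\Psi(r)$ is again $C$-isolated at $\theta$.*

*Proof.* Normalize $\|\Psi\|_{\theta+1}=1$. Put $\epsilon=p^{-e}$, $V=V_{r_0}$ and $E_r=V_r-V$. Choose a decomposition (4.1) for each member of an orthonormal basis of $S_\theta$. We obtain linear maps $\Lambda:S_\theta\to S_\theta$ and $\eta:S_\theta\to\mathbf{C}_p$ such that

$$(4.3)\qquad x=(\beta-V)\Lambda x+\eta(x)\beta\Psi,$$

and such that $\|\Lambda x\|_{\theta+1}$, $\|\beta\Lambda x\|_\theta$ and $|\eta(x)|$ are at most $C\|x\|_\theta$.

Consider the analytic functions $x$ from the disc to $S_\theta$ with $\|x\|_\theta\le\epsilon$. By Lemma 2.4, the map

$$x\longmapsto E_r(\Psi+\Lambda x)-\eta(x)\beta\Lambda x$$

preserves this set and has Lipschitz constant at most $C^2\epsilon<1$. Let $x(r)$ be its fixed point. It vanishes at $r_0$. Put

$$\Psi(r)=\Psi+\Lambda x(r),\qquad\beta(r)=\beta\,\big(1+\eta(x(r))\big).$$

Combining (4.3) with the fixed point equation gives $V_r\Psi(r)=\beta(r)\Psi(r)$. Also, $\|\Psi(r)-\Psi\|_{\theta+1}$ and $|\beta(r)/\beta-1|$ are at most $C\epsilon<1$.

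Finally, fix $r$. The linear map

$$x\longmapsto(\beta(r)-V_r)\Lambda x+\eta(x)\beta(r)\Psi(r)$$

differs from the identity of $S_\theta$ by

$$(\beta(r)-\beta)\Lambda x-E_r\Lambda x+\eta(x)\big(V_r\Psi(r)-V\Psi\big).$$

This has norm at most $C^2\epsilon\|x\|_\theta$. The map is therefore a surjective isometry, and $\Psi(r)$ is $C$-isolated. $\square$

The next result says that the Atkin–Lehner involution costs only a factor $p$ in the constant $C$, whatever the weight.

**Theorem 4.7.** *Let $n\geq0$ be divisible by $p-1$. Let $\Phi$ be an eigenvector of $V_n^+$, with eigenvalue $\alpha$ satisfying $0<|\alpha|<1$. Assume that $\Phi$ is $C$-isolated at $m-3/2$ and has non-zero classical part $\phi$. Then $V_n^-$ has an eigenvector $\Psi$, with eigenvalue $\beta=p^{2n+1}/\alpha$ and classical part $w\phi$, which is $pC$-isolated at $1/2$. Moreover, $\|\Psi\|_{3/2}=\|w\phi\|_{3/2}$.*

*Proof.* Write $V^\pm=V_n^\pm$. We have $\tau_n^\pm(x)=\psi(x)^{\pm1}x^n$. Since $t$ commutes with $w$, Lemma 2.5 gives

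$$(4.4)\qquad w(V^+)^{-1}=p^{-2n-1}V^-w\quad\text{on }M(n,\psi).$$

In particular, $V^-w\phi=\beta w\phi$.

We first solve (4.1) in the classical space. Let $x\in M(n,\psi^{-1})$ and put $x'=V^+wx$. By Lemma 2.4 and (2.3),

$$\|x'\|_{m-3/2}\le\|wx\|_{m-1/2}=p^{(1-m)n}\|x\|_{1/2}.$$

Lift $x'$ by the isometric section, apply (4.1) and (4.2) for $\Phi$, and take classical parts. This gives

$$x'=(\alpha-V^+)\xi'+\alpha\zeta',\qquad\zeta'\in\mathbf{C}_p\phi,$$

where $\|\alpha\xi'\|_{m-3/2}$ and $\|\alpha\zeta'\|_{m-3/2}$ are at most $C\|x'\|_{m-3/2}$. Applying the operator (4.4), we get

$$x=(\beta-V^-)\xi+\beta\zeta,\qquad\xi=-\beta^{-1}w\xi',\quad\zeta=\beta^{-1}w\zeta'.$$

By (2.3) again,

$$\|\xi\|_{3/2}=|\alpha\beta|^{-1}p^{(m-3)n}\|\alpha\xi'\|_{m-3/2}\le p^{2n+1}p^{(m-3)n}p^{(1-m)n}C\|x\|_{1/2}=pC\|x\|_{1/2}.$$

The same bound holds for $\zeta$. As in (4.2), the norms $\|\beta\xi\|_{1/2}$ and $\|\beta\zeta\|_{1/2}$ are then also at most $pC\|x\|_{1/2}$.

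Next, we treat the kernel in (2.2). The moments of degree at most $2n$ vanish on $S^0_{1/2}$. For $x$ in this space, we therefore have

$$\|V^-x\|_{1/2}\le\|x\|_{3/2}\le p^{-2n-1}\|x\|_{1/2}.$$

Since $|\alpha|<1$, we have $|\beta|>p^{-2n-1}$. Hence $\beta-V^-$ is invertible on $S^0_{1/2}$, and

$$(4.5)\qquad\|(\beta-V^-)^{-1}x\|_{3/2}\le p^{-2n-1}|\beta|^{-1}\|x\|_{1/2}\le\|x\|_{1/2}.$$

Let $\Psi_0$ be the lift of $w\phi$ by the section. We have $\|\beta w\phi\|_{1/2}=\|V^-w\phi\|_{1/2}\le\|w\phi\|_{3/2}$. So $x_0=(\beta-V^-)\Psi_0$ lies in $S^0_{1/2}$ and satisfies $\|x_0\|_{1/2}\le\|w\phi\|_{3/2}$. Put $\Psi=\Psi_0-(\beta-V^-)^{-1}x_0$, with the inverse taken on $S^0_{1/2}$. This is an eigenvector with classical part $w\phi$. It has the stated norm by (4.5).

Finally, let $x\in S_{1/2}$ be arbitrary. Decompose its classical part as above. Lift $\xi$ by the section, and lift $\zeta$ to a multiple of $\Psi$. The remainder $x-(\beta-V^-)\xi-\beta\zeta$ lies in $S^0_{1/2}$ and has norm at most $pC\|x\|_{1/2}$ there. By (4.5), it can be absorbed into $\xi$ without exceeding the bound $\|\xi\|_{3/2}\le pC\|x\|_{1/2}$. $\square$

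## 5. The Eisenstein point

We still need one eigenvector on which $Q$ is non-zero. The constant function $1\in M(0,1)$ satisfies $U=p$ and $T_\ell=\ell+1$, and the integral of its cube is $1$. We shall deform it across $\mathcal{W}$. The following lemma is a quaternionic version of a theorem of Majumdar [19] on the critical Eisenstein series of weight two, which extends work of Bellaïche and Chenevier [1]. We include a proof in our setting.

**Lemma 5.1.** *In weight $\tau=1$, the joint generalized eigenspace in $S_{1/2}$ for $U=p$ and $T_\ell=\ell+1$ $(\ell\nmid pq)$ is a line. It is spanned by a form $\Phi_0$ with classical part $1$.*

*Proof.* Taking this generalized eigenspace is exact on (2.2). In $M(0,1)$, it consists of the constants, because a newform of weight two has $|a_\ell|_\infty\le2\sqrt\ell$. It thus suffices to show that $S^0_{1/2}$ contains no eigenvector $\Phi$ with these eigenvalues.

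Such a $\Phi$ has bounded moments, and $\Phi(g)$ kills the constants. Define $\Phi'(g)(df/dz)=\Phi(g)(f)$. The constructions of section 2 apply equally to the weights $x^{-1}\tau(x)$ with $\tau\in\mathcal{W}$. Differentiating (2.1), we find that $\Phi'$ is a non-zero form of weight $x^{-1}$ with

$$U\Phi'=\Phi',\qquad T_\ell\Phi'=(\ell+1)\Phi'.$$

By [2], this system of eigenvalues lies in a family of slope zero. It is therefore a limit of systems of slope zero in the weights $x^{r_j}$, where $r_j=(p-1)p^j-1$. These systems are classical, since $U$ has norm less than $1$ on the kernel in (2.2). They come from $p$-ordinary newforms of level $q$ and weight $2r_j+2$.

There are finitely many Hida families of tame level $q$. Passing to a subsequence, we obtain a cuspidal Hida family with a specialization at which

$$a_\ell=1+\ell^{-1}\quad(\ell\nmid pq),\qquad a_p=1.$$

The Galois representation of this family is absolutely irreducible and unramified outside $pq$. Its restriction to the decomposition group at $p$ has an unramified quotient of rank one, on which Frobenius acts by $a_p$; see [10] and [25].

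Localize the normalized coefficient ring at the above specialization. We get a discrete valuation ring whose residue field $E$ is finite over $\mathbf{Q}_p$. The residual representation has semisimplification $E\oplus E(-1)$. By Ribet's lemma [22], some lattice has a non-split reduction

$$0\to E\to\bar\varrho\to E(-1)\to0.$$

Locally at $p$, the representation $\bar\varrho$ also has a trivial quotient, so the extension splits there. We have found a non-zero class in

$$H^1(\mathbf{Z}[1/pq],E(1))=\mathbf{Z}[1/pq]^\times\otimes E$$

which vanishes in $H^1(\mathbf{Q}_p,E(1))$. But the classes of $p$ and $q$ are independent in the latter group, because $\mathrm{ord}_p(p)=1$, $\mathrm{ord}_p(q)=0$ and $\log_pq\neq0$. This is a contradiction. $\square$

We can now choose the operator $T$ of section 2. In weight $1$, the slope one subspace of $U$ is finite-dimensional. It contains the slope one subspace of $tU$, since $t$ is an isometry commuting with $U$. Let $(u_i,\lambda_i)$ be the systems of eigenvalues of $U$ and of the $T_\ell$ on it, with $(u_0,\lambda_0)$ the system of Lemma 5.1. For $i\neq0$, the expression

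$$u_i(1+p\lambda_i(T))-u_0(1+p\lambda_0(T))$$

is a non-zero affine function of the coefficients of $T$. Fix $T$ so that none of these finitely many expressions vanishes. Then the eigenvalue $\alpha_0$ of $tU$ on $\Phi_0$ is simple. Moreover $Q(\Phi_0)=1$, since $\kappa_\tau=1$ for $\tau=1$.

**Theorem 5.2.** *For all $r_0\in\mathbf{Z}_p$ outside a countable set, $V_{r_0}^+$ has a simple eigenvalue $\alpha$ with $0<|\alpha|<1$, whose eigenvector $\Phi$ satisfies $Q(\Phi)\neq0$.*

*Proof.* Let $F(\tau,Z)=\det(1-ZtU\,|\,S_{1/2})$ for $\tau\in\mathcal{W}$. The Fredholm resolvent is entire in $Z$; see [23] and [5]. Hence

$$\Phi(\tau,Z)=F(\tau,Z)(1-ZtU)^{-1}\Phi_0$$

is analytic on $\mathcal{W}\times\mathbf{A}^1$. It is killed by $1-ZtU$ wherever $F$ vanishes. Put

$$N(\tau,Z)=Q(\Phi(\tau,Z))\,\frac{\partial F}{\partial Z}(\tau,Z).$$

At the point $x_0=(1,\alpha_0^{-1})$, the series $F$ has a simple zero in $Z$, and $\Phi(x_0)$ is a non-zero multiple of $\Phi_0$. Thus, $N(x_0)\neq0$.

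By Lemma 2.1(i), the operator $tU$ differs from its value at $\tau=1$ by an operator of norm less than $1$. So the reduction of $F$ is a polynomial in $Z$ independent of $\tau$. Weierstrass preparation gives $F=F_0F_1$, where for every $\tau$ the zeros of $F_0$ satisfy $|Z|=1$ and those of $F_1$ satisfy $|Z|>1$.

Let $\mathcal{E}$ be the irreducible component of $\{F_1=0\}$ through $x_0$. By [6, section 4.2], an irreducible component of a Fredholm hypersurface is again a Fredholm hypersurface. That is, $\mathcal{E}$ is the zero set of an entire series $1+\sum_{j\ge1}b_j(\tau)Z^j$. Some $b_j$ is non-zero, so $\mathcal{E}$ has a point above all but finitely many $\tau\in\mathcal{W}$.

Since $N(x_0)\neq0$, the function $N$ has only finitely many zeros on each bounded part of the irreducible curve $\mathcal{E}$. Consequently, for all but countably many $r_0$, there is a point $(\tau_{r_0}^+,\alpha^{-1})$ of $\mathcal{E}$ at which $N\neq0$. This point gives the required eigenvalue and eigenvector. $\square$

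## 6. Distribution of zeros

We now combine the three preceding sections.

*Proof of Theorem 1.3.* Let $r_0$, $\alpha$ and $\Phi$ be as in Theorem 5.2, with $\|\Phi\|_{m-1/2}=1$. The vector $\Phi$ is $C$-isolated at $m-3/2$ for some $C$. Choose $e$ with $p^{-e}<(pC)^{-2}$. Lemma 4.4 gives an analytic family of $C$-isolated eigenvectors $\Phi(r)$ on the disc

$$\mathcal{B}=\{r:|r-r_0|\le p^{-e}\},$$

with eigenvalues of absolute value $|\alpha|$. Applying $V_r^+$ repeatedly, we see that this family is analytic with values in $S_{1/2}$. After increasing $e$, we may assume that $|Q(\Phi(r))|$ is a positive constant $c_1$ on $\mathcal{B}$. Put

$$\Omega=r_0+p^{e+1}\mathbf{Z}_p .$$

Let $n\in\Omega$ be a positive integer divisible by $p-1$. The classical part $\phi_n$ of $\Phi(n)$ is non-zero by (3.2), and it is an eigenform by Lemma 4.3. Theorem 4.7 gives an eigenvector $\Psi_n$ of $V_n^-$, with classical part $w\phi_n$, which is $pC$-isolated at $1/2$. By (2.3) and Lemma 2.4,

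$$\|\Psi_n\|_{3/2}=p^{(m-3)n}\|\phi_n\|_{m-3/2}\le p^{(m-3)n}|\alpha|^{-1}.$$

The constant $pC$ does not depend on $n$. Thus, Lemma 4.4, applied with center $n$, extends $\Psi_n$ to a family $\Psi_n(r)$ over the whole disc $\mathcal{B}$. Its eigenvalues satisfy

$$(6.1)\qquad|\beta_n(r)|=p^{-2n-1}|\alpha|^{-1}.$$

Define an analytic function on $\mathcal{B}$ by

$$Q_n(r)=Q(\Psi_n(r)).$$

We have $\|\Psi_n(r)\|_{1/2}\le|\beta_n(r)|^{-1}\|\Psi_n(r)\|_{3/2}\le p^{(m-1)n+1}$. By (3.1),

$$(6.2)\qquad\sup_{r\in\mathcal{B}}|Q_n(r)|\le c_0\,p^{3(m-1)n+3}.$$

The eigenvalue $y$ of $u$ on $\phi_n$ has $|y|=p^n|\alpha|$, because $t$ acts by a unit. For large $n$, Lemma 3.4 applies with $\chi=\psi$. Together with (3.2), it gives

$$(6.3)\qquad|Q_n(n)|\geq|y|^{-A}|Q(\Phi(n))|\geq c_1p^{-An}.$$

Suppose that $Q_n$ vanishes at distinct points $r_1,\dots,r_h$ of $\Omega$. Each factor $(r-r_i)/p^e$ has Gauss norm $1$ on $\mathcal{B}$ and absolute value at most $1/p$ at $r=n$. Dividing $Q_n$ by these factors, we get

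$$|Q_n(n)|\le p^{-h}\sup_{r\in\mathcal{B}}|Q_n(r)|.$$

By (6.2) and (6.3), it follows that $h\le Bn$, with $B$ independent of $n$.

Now let $r\in\Omega$ be a positive integer with $Q_n(r)\neq0$. The classical part of $\Psi_n(r)$ is non-zero by (3.2). By Lemma 4.3, it is an eigenform in $M(r,\psi^{-1}\omega^{-r})$. By Lemma 3.1 and Proposition 3.3, it corresponds to a newform $f_{n,r}$ of weight $2r+2$ on $\Gamma_0(qp^{2m})$ which satisfies (1.1).

For fixed $r$, different values of $n$ give different eigenvalues, by (6.1). By Lemma 3.1, they give different newforms. $\square$

*Proof of Theorems 1.2 and 1.1.* The classes $\Omega$ of Theorem 1.3 cover $\mathbf{Z}_p$ outside a countable set. Choose finitely many of them, $\Omega_1,\dots,\Omega_s$, whose union has measure at least $1-\varepsilon/2$. Let $B$ be the largest of their constants, and put $\lambda=\varepsilon/(4sB)$.

Let $R$ be large. For each $i$, let $\mathcal{N}_i$ be the set of integers $n\le\lambda R$ to which Theorem 1.3 applies for $\Omega_i$. Apart from finitely many integers, these form an arithmetic progression. Hence $\#\mathcal{N}_i\geq c_2R$ for some $c_2>0$ independent of $R$.

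Each $n\in\mathcal{N}_i$ has at most $B\lambda R$ exceptional integers $r$. Counting pairs $(n,r)$, we see that at most $2B\lambda R$ positive integers $r\in\Omega_i$ are exceptional for more than half of the $n\in\mathcal{N}_i$. Every other positive integer $r\le R$ in $\Omega_i$ satisfies

$$\nu(2r+2)\geq\frac{c_2R}{2}\geq\frac{c_2}{8}(2r+2).$$

In total we have discarded at most $2sB\lambda R=\varepsilon R/2$ integers. The inequality thus holds for at least $(1-\varepsilon)R-O(1)$ positive integers $r\le R$. This proves Theorem 1.2.

Taking $\varepsilon=1/2$ and summing over the weights gives $\sum_{k\le K}\nu(k)\gg K^2$. There are $O(K^2)$ newforms of weight at most $K$ on $\Gamma_0(qp^{2m})$, so Theorem 1.1 follows. $\square$
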